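\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[titletoc,title]{appendix}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pr}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{df}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Cells of Equal-Pressure Foams\\ Can Have Arbitrarily Many Faces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kusner bounded the average number of faces per cell of an equal-pressure foam from below. It has remained open whether there is an upper bound, and whether the cells of such foams fall into finitely many combinatorial types. By trapping screw dislocations in a stack of soap films, we construct for every $N$ a triply periodic foam in $\R^3$ which obeys Plateau's laws, whose faces are minimal surfaces, and whose cells are all congruent and have at least $N$ neighbours each.
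\end{abstract}

\section{Introduction}

In a dry foam, the mean curvature of a face is proportional to the pressure difference across it. If all pressures agree, the faces are minimal surfaces and no gas diffuses between the cells. The classical example is Kelvin's foam \cite{Kelvin}. Its cells have $14$ faces, as do those of Williams' variant \cite{Williams}. Kusner \cite{Kusner} deduced from the Gauss--Bonnet formula that the cells of a periodic equal-pressure foam have on average at least $13.39\ldots$ faces. Two questions in the opposite direction go back to the 1990s, see \cite{Kusner,SM,Sullivan}. Is the average number of faces bounded from above? Do only finitely many combinatorial types of cells occur?

For convex polyhedra the analogous question was answered by Delone \cite{Delone}: if a crystallographic group acts transitively on the tiles of a convex face-to-face tiling, then the number of faces is bounded. For foams, the general existence theorems of Choe \cite{Choe} and of Cesaroni and Novaga \cite{CN} produce equal-pressure examples from fundamental domains of least area, but they do not tell how many faces these have. In this paper we show that the answer to both questions is no, even if a crystallographic group acts simply transitively on the cells.

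A word on terminology is needed. By a cell we mean a connected component of the complement of the films. Our cells are bounded, and the large number that we count is the number of distinct neighbouring cells. We do not prove that the cells are homeomorphic to balls.

Let us describe the foam. A cell is essentially a hexagonal wafer of thickness $1$ and large width $L$. The wafers are stacked in columns over a planar honeycomb, and neighbouring columns meet along a zigzag wall. The $120$ degree condition makes the two stacks at a wall differ in height by a number in $\frac12+\Z$. This number may jump by $1$ at some points of the wall, which are screw dislocations. Each of them gives every adjacent cell a new neighbour.

Dislocations cost area of order $\log L$ and can glide along the walls, so one expects them to annihilate. However, three numbers in $\frac12+\Z$ cannot add up to zero. Hence each vertex of the honeycomb carries half a dislocation, which cannot leave it. Since dislocations of equal sign repel each other, an edge with two positive end points confines any number of positive dislocations. The proof consists of four steps:
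\begin{enumerate}[\upshape (i)]
\item a calibration splits the area into a constant and a non-negative excess;
\item every competitor with small excess has a phase, whose vortices are the dislocations;
\item a sharp logarithmic lower bound shows that almost minimizers in a suitable class stay away from the boundary of this class;
\item a minimizer in the class is therefore a soap film, and its neighbours can be counted by a degree.
\end{enumerate}
Step (i) uses the paired calibrations of Lawlor and Morgan \cite{LawlorMorgan}, and step (iii) uses the ball construction of Jerrard \cite{Jerrard} and Sandier \cite{Sandier}. The link between minimal surfaces and screw dislocations is familiar from smectic liquid crystals \cite{KL}. Local minimizers containing screw dislocations are known in lattice models \cite{ADGP,HO}. There the dislocations are pinned by the lattice, a mechanism which is absent here.

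\textit{Outline.} Section \ref{Sec: setting} fixes the symmetry group and recalls the compactness and regularity results that we need. Steps (i), (ii) and (iii) are carried out in Sections \ref{Sec: excess}, \ref{Sec: phase} and \ref{Sec: trap}. The main result, Theorem \ref{main}, is stated and proved in Section \ref{Sec: main}. Appendix \ref{App} contains the construction of a comparison foam.

\section{The geometric setting}\label{Sec: setting}

\begin{df}\label{Def: foam}
A closed subset of $\R^3$ is an \emph{equal-pressure foam} if
\begin{enumerate}[\upshape (i)]
\item near each of its points it is the image of a plane, of three half-planes meeting at $120$ degrees, or of the cone over the edges of a regular tetrahedron, under a $C^1$-diffeomorphism whose differential at that point is an isometry;
\item its \emph{faces}, the components of the set of points of the first kind, are minimal surfaces;
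\item its \emph{cells}, the components of its complement, are bounded.
\end{enumerate}
Two cells are \emph{neighbours} if they share a face.
\end{df}
By (i), any two cells with a common boundary point are neighbours.

\subsection{Tiles and columns}

We write points of $\R^3$ as $(x,z)$ with $x=(x_1,x_2)$ and call the $z$-direction vertical. Let $H\subset\R^2$ be the regular hexagon with centre $0$ which has the side
$$
I=[v_-,v_+],\qquad v_\pm=\Big(\frac L2,\pm\frac{L}{2\sqrt3}\Big).
$$
Put $h=\sqrt3L/2$, and let $G$ be the group generated by
$$
t(x)=(x_1+L,\,x_2),\qquad g(x)=(L/2-x_1,\,x_2+h).
$$
It acts freely on $\R^2$ and simply transitively on the hexagons $AH$, $A\in G$, of a honeycomb. The quotient $Q=\R^2/G$ is a flat Klein bottle. Every vertex is equivalent to exactly one of $v_\pm$, and distinct images of $I$ are at least $L/2$ apart. The group $\Gamma=G\times\Z$ acts freely on $\R^3$ by $(A,n)(x,z)=(Ax,z+n)$. Translations in the $x_2$-direction commute with $\Gamma$.

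A \emph{tile} is a set $K\subset\R^3$ of finite perimeter whose images $\gamma K$, $\gamma\in\Gamma$, partition $\R^3$ up to null sets. Its \emph{area} is $\cA(K)=\frac12P(K)$. We use the standard facts on sets of finite perimeter, their slices and their partitions from \cite[Chapters 3 and 4]{AFP}.

The \emph{column} $E_A$ is the image of $AK$ in $\R^2\times(\R/\Z)$. We denote the length of its slice over $x$ by $\theta_A(x)$, so that $\sum_A\theta_A=1$. For $U\subset\R^2$ we write $|E_A\cap U|$ for the volume of the part of $E_A$ over $U$, and likewise for other sets. The symbol $B_r(x)$ always denotes a disc in the plane.

We regard the interface $\Sigma=\bigcup_\gamma\partial^*(\gamma K)$ as a subset of $\R^2\times(\R/\Z)$, with unit normal $\nu=(\nu',\nu_3)$. At almost every point of $\Sigma$ exactly two of the sets $\gamma K$ meet. The point is a \emph{sheet point} if they belong to the same column, and a \emph{wall point} otherwise. Let $\mu$ and $\mu_w$ be the projections to $\R^2$ of the measure $\cH^2$ on $\Sigma$ and on the set of wall points, respectively. Then
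\begin{equation}\label{theta}
|D\theta_A|\le\mu_w,\qquad 1_{\{0<\theta_A<1\}}\,dx\le\mu_w .
\end{equation}
Functions and measures invariant under $G$ are also regarded as objects on $Q$.

\subsection{Regularity and compactness}

\begin{theo}\label{Theo: Taylor}
\emph{(\cite{MT}, \cite{Taylor}; see also \cite[Section 4]{CN} and \cite{LeonardiMaggi}).}
Suppose that a countable partition of $\R^3$ with locally finite total perimeter minimizes the total perimeter under modifications in any ball of radius $1/4$. Then the partition is locally finite, and the closure of its interface satisfies {\upshape(i)} and {\upshape(ii)} of Definition \ref{Def: foam}.
\end{theo}

\begin{lem}\label{Lem: compact}
Fix $L$ and let $K_n$ be tiles of bounded area. Along a subsequence there are tiles $\widehat K_n$ with $|K_n\triangle\widehat K_n|\to0$ and $\cA(\widehat K_n)\le\liminf_m\cA(K_m)$ for every $n$.
\end{lem}
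\begin{proof}
By the concentration compactness and semicontinuity lemmas in \cite[Section 3]{CN}, along a subsequence there are sets $K^i$ and elements $\gamma_n^i\in\Gamma$, with $(\gamma^i_n)^{-1}\gamma_n^j\to\infty$ for $i\ne j$, such that
$$
(\gamma_n^i)^{-1}K_n\to K^i\ \text{ in }L^1_{\rm loc},\qquad \sum_i|K^i|=|H|,\qquad \sum_iP(K^i)\le\liminf_m P(K_m).
$$
The sets $\gamma K^i$ are pairwise disjoint up to null sets, because the $K_n$ are tiles. Hence $\widehat K_n=\bigcup_i\gamma_n^iK^i$ is a tile with the asserted area bound. Dominated convergence gives $|\widehat K_n\setminus K_n|\to0$, and the two sets have the same volume.
\end{proof}

\section{Calibration and excess}\label{Sec: excess}

From now on $k$ is a fixed odd positive integer, $L$ is large, and
$$
\beta=\frac1{8k+6},\qquad \lambda=\log L,\qquad \rho=L^{1-\beta},\qquad \cA_0=|H|+\frac32L .
$$
Constants $C$ may depend on $k$, but not on $L$ or on the tile. Statements involving $o(\cdot)$ or $\ll$ refer to a sequence $L\to\infty$ with one tile for each $L$. Let $H_r$ be the closed $r$-neighbourhood of $H$, and set $\out(K)=|K\setminus(H_\rho\times\R)|$.

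\begin{df}
A tile is \emph{controlled} if $\out(K)\le\rho$ and $\cA(K)\le\cA_0+k\lambda$.
\end{df}
In this section and the next, all tiles are controlled.

\subsection{The excess measure}

Put $c_A=A(0)/L$. If $AH$ and $BH$ are adjacent, then $c_B-c_A$ is a unit normal of their common edge. We say that $A$ is \emph{near} $x$ if $x\in AH_{2\rho}$.

Choose smooth functions $\chi,\widetilde\chi:\R^2\to[0,1]$ with gradients $O(1/\rho)$, such that $\chi=1$ on $H_\rho$, $\chi=0$ outside $H_{2\rho}$, $\widetilde\chi=1$ on $H_{2\rho}$ and $\widetilde\chi=0$ outside $H_{3\rho}$. With $\chi_A=\chi\circ A^{-1}$ and $\widetilde\chi_A=\widetilde\chi\circ A^{-1}$, define
$$
b=\frac{\sum_A\widetilde\chi_Ac_A}{\sum_A\widetilde\chi_A},\qquad \xi_A=\chi_A(c_A-b).
$$
At each point at most three hexagons contribute to $b$, and they are mutually adjacent. Thus $|c_A-b|\le2/3$ wherever $\chi_A>0$. The identity
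\begin{equation}\label{xi}
\xi_B-\xi_A=\chi_A\chi_B(c_B-c_A)+\chi_B(1-\chi_A)(c_B-b)-\chi_A(1-\chi_B)(c_A-b)
\end{equation}
therefore gives $|\xi_B-\xi_A|\le1-\frac13(1-\chi_A\chi_B)$. We define a function $a\ge0$ on $\Sigma$ by
$$
a=\begin{cases}
1-|\nu_3| &\text{at sheet points},\\[2pt]
1-\frac{\sqrt3}2\,\nu'\cdot(\xi_B-\xi_A)-\frac12|\nu_3| &\text{at wall points, with $\nu$ from $E_A$ to $E_B$}.
\end{cases}
$$

For almost every $x$, the vertical circle over $x$ meets $\Sigma$ in finitely many points, and these are exactly the points at which the vertical line passes from one set $\gamma K$ to another. For such $x$, let $n(x)$ be the number of sheet points plus half the number of wall points on the circle. There is at least one point, and there cannot be exactly one wall point. Hence either $n(x)\ge3/2$, or $n(x)=1$ and one of the following holds:
\begin{enumerate}[\upshape (S1)]
\item only one of the slices $(AK)_x$, $A\in G$, is non-empty, and it is an interval of length $1$;
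\item exactly two of these slices are non-empty, and they are intervals of total length $1$ whose midpoints differ by a number in $\frac12+\Z$.
\end{enumerate}
We call $x$ \emph{simple} if $n(x)=1$. The \emph{excess} $e$ is the $G$-invariant measure
$$
e(U)=\int_{\Sigma\cap(U\times\R/\Z)}a\,d\cH^2+\int_U(n-1)\,dx .
$$

\begin{lem}\label{Lem: excess}
\begin{enumerate}[\upshape (i)]
\item $e(Q)=\cA(K)-\cA_0+O(1)$. In particular $e(Q)\le C\lambda$.
\item $\mu\le C(dx+e)$. If almost no point of a Borel set $Z$ is simple, then $|Z|+\mu(Z)\le Ce(Z)$.
\item At a wall point between $E_A$ and $E_B$ over $x$ with $a<1/8$, both $A$ and $B$ are near $x$, and
$$
\big|\nu'-\tfrac{\sqrt3}2(c_B-c_A)\big|+\big||\nu_3|-\tfrac12\big|\le C\sqrt a .
$$
\item Let $|y|\le1$ and $\kappa>0$. Suppose that $y\cdot(c_B-c_A)\ge\kappa$ whenever $B\ne A$ and both are near $x$. Then the outer normal of $E_A$ over $x$ satisfies $y\cdot\nu'\ge\frac34\kappa-C_\kappa a$.
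\item $\mu_w(B_r(x))\le C(r+\lambda)$ for all $x$ and all $r\le L$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By equivariance and the divergence theorem, the integral of $\nu'\cdot(\xi_B-\xi_A)$ over the walls modulo $G$ equals $-\int_{E_1}\dv\xi_1$. On $H_\rho$ we have $-\dv\xi_1=\dv b$, and elsewhere both sides are $O(1/\rho)$. Since $b-x/L$ descends to a vector field on $Q$,
$$
-\int_{E_1}\dv\xi_1=\int_Q\dv b+O(1)=\frac{2|H|}L+O(1)=\sqrt3L+O(1).
$$
By the area formula, the terms with $|\nu_3|$ in the definition of $a$ integrate to $-\int_Qn$. Adding up gives (i).

(ii) We have $1\le C(a+|\nu_3|)$ on $\Sigma$, and the projection of $|\nu_3|\cH^2$ is at most $2n\,dx$. Moreover $n\le3(n-1)$ at almost every point which is not simple.

(iii) Let $v=(\frac{\sqrt3}2(\xi_B-\xi_A),\pm\frac12)$, with the sign of $\nu_3$. Then
$$
2a=|\nu-v|^2+1-|v|^2\ge|\nu-v|^2+\tfrac14(1-\chi_A\chi_B).
$$
Together with \eqref{xi} this proves (iii), and (iv) follows from (iii).

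(v) The field $V(x)=x/\max(|x|,L)$ satisfies $V(x)\cdot c_B\ge1/3$ if $1$ and $B\ne1$ are near $x$. By (iv),
\begin{equation}\label{V}
V\cdot\nu'\ge\tfrac14-Ca\ \text{ on }\partial^*E_1,\qquad |V|\le1,\qquad|\dv V|\le2/L .
\end{equation}
Multiply $V$ by a cut-off function between a disc of radius $r$ and the concentric disc of radius $2r$. The divergence theorem bounds the perimeter of $E_1$ over the smaller disc by $C(r+\lambda)$. The same holds for every column. Only boundedly many columns are near a point of the disc, and $a\ge1/8$ on the walls of all the others.
\end{proof}

\subsection{The shape of the columns}

The first consequence of Lemma \ref{Lem: excess} is that a part of a column of small relative volume is in fact almost absent. Let $c_0=10^{-4}$.

\begin{lem}\label{Lem: clearing}
Let $F\subset E_A$ have finite perimeter, with $\cH^2(\partial^*F\setminus\partial^*E_A)\le C\lambda$. Let $\varphi:\R^2\to\R$ be $1$-Lipschitz and $M(s)=|F\cap\{\varphi<s\}|$. If $0<r\le L$ and $M(r)\le c_0r^2$, then $M(0)\le C'\lambda^2$.
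\end{lem}
\begin{proof}
We may take $A=1$. Let $P(s)$ be the perimeter of $F\cap\{\varphi<s\}$. By the coarea formula, for almost every $s$ the part of its boundary outside $\partial^*E_1$ has area at most $M'(s)+C\lambda$. Also $\int_{\partial^*E_1}a\le2e(Q)$. So \eqref{V} and the divergence theorem give
\begin{equation}\label{ODE}
P\le 8M/L+5M'+C\lambda .
\end{equation}
If $\theta$ denotes the length of the slices of this set, the planar Sobolev inequality yields $M=\int\theta^2+\int\theta(1-\theta)\le P^2+P$. Hence $P\ge\frac12\sqrt M$ whenever $M\ge1$.

Suppose that $M(0)>C'\lambda^2$ with $C'$ large. On $(0,r)$ the first and the last term on the right of \eqref{ODE} are then each at most $\frac18\sqrt M$. It follows that $(\sqrt M)'\ge1/40$ almost everywhere. As $M$ is monotone, $M(r)\ge r^2/1600$, a contradiction.
\end{proof}

Taking $F=E_A$ and $\varphi=|\cdot-x|-r$, we obtain a constant $C_*$ such that
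\begin{equation}\label{growth}
|E_A\cap B_r(x)|>C_*\lambda^2\quad\Longrightarrow\quad|E_A\cap B_{r+s}(x)|>c_0s^2\quad\text{for }0<s\le L .
\end{equation}

Next let $v$ be a vertex of the honeycomb with adjacent hexagons $A_iH$, $i=1,2,3$. Near $v$ these hexagons coincide with the closures of the sectors $v+S_i$, where $S_i=\{y:y\cdot(c_{A_i}-c_{A_j})>0\text{ for }j\ne i\}$.

\begin{lem}\label{Lem: blow}
Let $|p-v|\le C\rho$ and $\lambda+\sqrt{\out(K)}\ll r\ll L$. Along a subsequence, the functions $\theta_{A_i}(p+r\,\cdot)$ converge in $L^1_{\rm loc}$ to the characteristic functions of a partition $F_1,F_2,F_3$ of the plane. If a point $P$ lies in the supports of all three limits, then $F_i=P+S_i$ for $i=1,2,3$. In particular there is at most one such point.
\end{lem}
\begin{proof}
Convergence to characteristic functions follows from \eqref{theta} and Lemma \ref{Lem: excess}(v). Over a disc of radius $O(r)$ about $p$, the other columns have total volume at most $\out(K)=o(r^2)$. So the limits form a partition.

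For a unit vector $y\in S_i$, Lemma \ref{Lem: excess}(iv) applied to $-y$ gives $\partial_y\theta_{A_i}\ge-C_ye$ on such a disc. As $\lambda/r\to0$, we get $\partial_y1_{F_i}\ge0$. Therefore $F_i$ contains $P'+S_i$ for each of its density points $P'$, and thus for each point $P'$ of its support. Since the three sectors $P+S_i$ partition the plane, the claim follows.
\end{proof}

We can now improve the bound $\out(K)\le\rho$.

\begin{pr}\label{Prop: centre}
After passing to a subsequence and translating each tile by at most $2\rho$ in the $x_2$-direction, we have $\out(K)\le C\lambda^2$.
\end{pr}
\begin{proof}
Apply Lemma \ref{Lem: blow} with $p=v$ and $r=\rho$, at $v_\pm$ and hence at every vertex. Each $F_i$ lies in the $1$-neighbourhood of $S_i$. We apply the Knaster--Kuratowski--Mazurkiewicz lemma to a large equilateral triangle with its corners on the bisectors of the $S_i$. It shows that the three supports have a common point $P(v)$. Thus $F_i=P(v)+S_i$ and $|P(v)|\le2$.

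Let $[v,v']$ be an edge of $AH$ with unit tangent $\tau$. Let $U$ be the rectangle of width $10\rho$ whose midline is the part of the edge at distance at least $20\rho$ from $v$ and $v'$. Only the two columns adjacent to the edge are near points of $U$. So $|\tau\cdot\nu'|\le C\sqrt a$ on the walls over $U$, and
$$
|\partial_\tau\theta_A|(U)\le C\sqrt{\mu_w(U)\,e(U)}\le C\sqrt{L\lambda}=o(\rho).
$$
Hence the restrictions of $\theta_A$ to any two squares of side $10\rho$ in $U$ differ, after translation, by $o(\rho^2)$ in $L^1$. Comparing the first square with the last, we see that $P(v)-P(v')$ is parallel to $\tau$.

The vertex $v_+$ is joined to $gv_-$ and to $tgv_-$ by edges which are not parallel, and $P(gv_-)=P(tgv_-)$. Thus $P(v_+)=P(gv_-)$. If this vector is $(P_1,P_2)$, then $P(v_-)=(-P_1,P_2)$, and the edge $I$ forces $P_1=0$. So $P(v)=(0,P_2)$ at all vertices.

Translate the tile by $(0,-\rho P_2)$. Lemma \ref{Lem: clearing} and \eqref{growth} remain valid, since their statements are invariant under translations. The volume of $E_1$ outside $H_{3\rho}$ is at most $\rho$. By the above, $|E_1\cap B_{\rho/4}(x)|=o(\rho^2)$ uniformly for $x\in H_{3\rho}\setminus H_{\rho/2}$, and so $|E_1\cap B_{\rho/8}(x)|\le C_*\lambda^2$ by \eqref{growth}. Covering with $O(L/\rho)$ such discs, we find that the volume of $E_1$ outside $H_{\rho/2}$ is at most $\rho+CL^\beta\lambda^2=o(\rho^2)$. Now apply Lemma \ref{Lem: clearing} with $\varphi=\rho-\dist(\cdot,H)$ and $r=\rho/2$.
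\end{proof}

\section{The phase of a tile}\label{Sec: phase}

\subsection{Definition and gradient estimate}

Let $X=L^1(G\times\R)$, and define the \emph{state} $\sigma(x)\in X$ by $\sigma(x)(A,z)=1_{AK}(x,z)$. It has norm $1$. Let $\mathcal S\subset X$ consist of the characteristic functions of all configurations of intervals as in (S1) or (S2). For $\sigma\in\mathcal S$ put
$$
\Phi(\sigma)=\exp(4\pi i\,m),
$$
where $m$ is the midpoint of an interval of $\sigma$. In case (S2) both intervals give the same value.

The map $\Phi$ is Lipschitz with an absolute constant. Indeed, if $\|\sigma-\sigma'\|<1/2$, then a longest interval of $\sigma$ meets the interval of $\sigma'$ with the same label $A$, and their midpoints differ by at most $\frac12\|\sigma-\sigma'\|$. We extend the real and imaginary parts of $\Phi$ to $X$ by McShane's formula. This keeps the Lipschitz bound and the invariance under $G$, which acts on $X$ by permuting the labels. The \emph{phase} of the tile is the bounded $G$-invariant function $w=\Phi\circ\sigma$. It is defined for every tile, controlled or not, and the phases of two tiles satisfy
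\begin{equation}\label{L1}
\int_Q|w-\widetilde w|\le C\,|K\triangle\widetilde K| .
\end{equation}

\begin{lem}\label{Lem: gradient}
Let $f$ be the density of the absolutely continuous part of $e$, and let $R_2$ be the set of points of type {\upshape(S2)}. Then $w\in BV(Q)$ and
$$
|Dw|\le4\pi\sqrt{2f}\,dx+C\sqrt f\,1_{R_2}\,dx+Ce .
$$
\end{lem}
\begin{proof}
For open $U$ we have $\sum_AP(AK;U\times\R)=2\mu(U)$. Estimating difference quotients of $\sigma$ therefore gives $|Dw|\le C\mu$. By Lemma \ref{Lem: excess}(ii), the singular part of $Dw$ and its part on the points which are not simple are bounded by $Ce$.

It remains to estimate the approximate gradient at almost every simple point. As $\Sigma$ is rectifiable, almost all simple points are covered by countably many measurable sets over which the points of $\Sigma$ lie on one or two $C^1$-graphs tangent to $\Sigma$. We may compute on each of these sets separately.

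In case (S1) there is one graph $u$, with $w=\exp(4\pi iu)$ and $f=\sqrt{1+|\nabla u|^2}-1$. Hence $|\nabla w|=4\pi\sqrt{2f+f^2}\le4\pi(\sqrt{2f}+f)$.

In case (S2) there are two graphs $u_1,u_2$, and $w=\exp(2\pi i(u_1+u_2))$. Here $f$ is the sum of $a/|\nu_3|$ over the two wall points. Orient both normals from the same column to the other one. Then their third components have opposite signs. If $a$ is below a small absolute constant at both points, Lemma \ref{Lem: excess}(iii) shows that the two slopes $-\nu'/\nu_3$ cancel up to an error $C\sqrt f$. Otherwise $f$ is bounded from below, and $1/|\nu_3|\le C(1+a/|\nu_3|)$ bounds both slopes by $Cf$.
\end{proof}

Let $W(x)$, $\bar\sigma(x)$ and $\bar\theta_A(x)$ be the averages of $w$, $\sigma$ and $\theta_A$ over $B_{1/\lambda}(x)$. They are Lipschitz in $x$. We call $x$ \emph{good} if $e(B_{1/\lambda}(x))\le\lambda^{-3}$, and \emph{bad} otherwise. A curve is good if all its points are.

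The \emph{total radius} of a finite family of discs is the sum of their radii. By taking a maximal disjoint family of discs, one sees the following for any measure $\eta$ of mass $M$:
\begin{equation}\label{cover}
\{x:\eta(B_{1/\lambda}(x))>\tau\}\ \text{ is covered by open discs of total radius at most }\frac{2M}{\tau\lambda}.
\end{equation}
In particular, the bad points of $Q$ are covered by discs of total radius $C\lambda^3$.

Let $x$ be good and $B=B_{1/\lambda}(x)$. By Lemma \ref{Lem: excess}(ii), we have $\mu(B)\le C\lambda^{-2}$, and all of $B$ except for a fraction $C/\lambda$ is simple. The Poincar\'e inequality, applied for each $(A,z)$, shows that the mean of $\|\sigma(x')-\sigma(x'')\|$ over $B\times B$ is at most $C\lambda\mu(B)\le C/\lambda$. We can thus fix a simple point $\hat x\in B$ with
\begin{equation}\label{hat}
\|\bar\sigma(x)-\sigma(\hat x)\|+|W(x)-w(\hat x)|\le C/\lambda .
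\end{equation}
In particular $|W(x)|\ge1-C/\lambda$. Moreover, Lemma \ref{Lem: gradient} gives $|\nabla W(x)|^2\le Ce(B)/|B|$ at almost every good point, whence
\begin{equation}\label{Dirichlet}
\int_{\{x\in Q:\ x\text{ good}\}}|\nabla W|^2\le C\lambda .
\end{equation}

\subsection{Degrees}

For a simple point $x$, let $m_A(x)$ be the midpoint of $(AK)_x$ if this slice is non-empty. The next lemma expresses the degree of $W$ through the contacts between the sets $\gamma K$.

\begin{lem}\label{Lem: loop}
Let a good closed curve $c$ be divided into consecutive arcs $c_1,\dots,c_l$ with $\bar\theta_{A_j}\ge1/5$ on $c_j$. Let $x_j$ be the point where $c_j$ ends and $c_{j+1}$ begins, with indices modulo $l$. Then
$$
\deg(W,c)=2\sum_{j=1}^l\big(m_{A_j}(\hat x_j)-m_{A_{j+1}}(\hat x_j)\big).
$$
\end{lem}
\begin{proof}
For $x\in c_j$, by \eqref{hat} the slice $(A_jK)_{\hat x}$ has length at least $1/6$, and $W(x)$ has the argument $4\pi m_{A_j}(\hat x)+\delta(x)$. Here $\delta(x)=O(1/\lambda)$ is the argument of $W(x)/w(\hat x)$, which does not depend on $j$.

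Subdivide $c_j$ into pieces on which $\bar\sigma$ and $W$ oscillate by less than $1/\lambda$. By \eqref{hat}, the increment of $m_{A_j}(\hat x)$ between the ends of a piece is $O(1/\lambda)$. So the increments of $4\pi m_{A_j}(\hat x)+\delta(x)$ and of a continuous argument of $W$ are both small and congruent modulo $2\pi$. Hence they are equal, and it remains to sum over all pieces.
\end{proof}

Every good closed curve has such a division, because at a good point some $\bar\theta_A$ exceeds $1/4$. Each change of column contributes an odd integer to the degree. So a non-zero degree requires at least two different columns among the $A_j$, and an odd degree requires at least three.

We say that $p$ \emph{has degree $D$ at scale $r$} if, for all $s$ in a subset of $(r,2r)$ of measure at least $r/2$, the circle $\partial B_s(p)$ is good and $W$ has degree $D$ on it.

\begin{lem}\label{Lem: location}
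Let $\out(K)\le C\lambda^2$ and $\lambda^3\ll r\ll\rho$, and let $p$ have degree $D\neq0$ at scale $r$. Then the following holds for large $L$.
\begin{enumerate}[\upshape (i)]
\item The point $p$ lies within $2\rho$ of an edge, and within $2\rho$ of a vertex if $D$ is odd.
\item If $D$ is odd, then no point $p'$ with $r\ll|p-p'|\le4\rho$ has odd degree at scale $r$.
\end{enumerate}
\end{lem}
\begin{proof}
Call $A$ present if $|E_A\cap B_{3r}(p)|>C_*\lambda^2$. The other columns have total volume at most $3C_*\lambda^2+\out(K)\le C\lambda^2$ over $B_{3r}(p)$. By \eqref{cover}, on one of the good circles of degree $D$ they all satisfy $\bar\theta_A\le1/10$. Hence at least two columns are present, and at least three if $D$ is odd. By \eqref{growth}, each present column satisfies
\begin{equation}\label{present}
|E_A\cap B_{4s}(p)|\ge c_0s^2\qquad\text{for }r\le s\le L .
\end{equation}
As $r^2\gg\out(K)$, this implies $\dist(p,AH)\le\rho+4r$, and (i) follows.

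For (ii), apply Lemma \ref{Lem: blow} with centre $p$ and scale $|p-p'|$. By \eqref{present} for $p$ and for $p'$, both the origin and some unit vector lie in the supports of all three limits. This is impossible.
\end{proof}

The last lemma of this section gives the sharp cost of a degree.

\begin{lem}\label{Lem: annulus}
Fix an integer $D$ and $0<\alpha_1<\alpha_2<1$, and put $r_i=L^{\alpha_i}$. Suppose that $\partial B_s(p)$ is good and has degree $D$ for all $s\in(r_1,r_2)$ outside a set of measure $r_1$. Then the annulus $U=B_{2r_2}(p)\setminus B_{r_1/2}(p)$ satisfies
$$
e(U)\ge\Big(\frac{D^2}{16\pi}(\alpha_2-\alpha_1)-o(1)\Big)\lambda .
$$
\end{lem}
\begin{proof}
Put $\ell=\log(r_2/r_1)$. On almost every one of the given circles, the integral of $|\nabla W|$ is at least $2\pi|D|(1-o(1))$. Integrating against $ds/s$, we obtain
$$
2\pi|D|\,\ell\,(1-o(1))\le\int_U\frac{d|Dw|(x)}{|x-p|}.
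$$
We insert Lemma \ref{Lem: gradient}. The term $Ce$ contributes at most $C\lambda/r_1$. By \eqref{theta} and Lemma \ref{Lem: excess}(v), the set $R_2$ has measure at most $Cs$ in a dyadic annulus of radius $s$. So the second term contributes at most $C\sqrt{\lambda/s}$ there, and $C\sqrt{\lambda/r_1}$ in total. By the Cauchy--Schwarz inequality, the first term contributes at most $4\pi\sqrt{2e(U)}\sqrt{2\pi(\ell+\log4)}$. Solving for $e(U)$ gives the claim.
\end{proof}

\section{Trapping the dislocations}\label{Sec: trap}

In terms of the phase, half a dislocation has degree $1$ and a full one has degree $2$. Accordingly we put
$$
d_0=d_{k+1}=1,\qquad d_1=\dots=d_k=2,\qquad \Lambda=\frac1{16\pi}\sum_jd_j^2=\frac{4k+2}{16\pi}<k .
$$

\begin{df}
A controlled tile is \emph{admissible} if there are points $q_0=v_-$, $q_1,\dots,q_k$, $q_{k+1}=v_+$ on $I$, with mutual distances at least $100\rho$, that have the following property. For each $j$, the set of $s\in(10\rho,20\rho)$ for which $W$ has no zero on $\partial B_s(q_j)$ and has degree $d_j$ there has measure at least $\rho$.
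\end{df}

\begin{pr}\label{Prop: upper}
For all large $L$ there is an admissible tile of area at most $\cA_0+\Lambda\lambda+C$.
\end{pr}
This tile is constructed in Appendix \ref{App}. We show next that any admissible tile with almost this area has exactly the prescribed dislocations, and that they are far apart.

\begin{pr}\label{Prop: trap}
Consider admissible tiles with $\cA(K)\le\cA_0+(\Lambda+o(1))\lambda$. After passing to a subsequence and translating in the $x_2$-direction, we have $\out(K)\le C\lambda^2$, and there exist
\begin{enumerate}[\upshape (i)]
\item points $q_0=v_-,q_1,\dots,q_k,q_{k+1}=v_+$, in this order on $I$ and with mutual distances $\gg\rho$;
\item points $p_j$ with $|p_j-q_j|\le2\rho$;
\item a union $\cN\subset Q$ of discs of total radius $o(\rho)$, containing the bad points and the $p_j$,
\end{enumerate}
such that the following holds. If a circle or the boundary of a rectangle lies within $30\rho$ of $I$ and avoids $\cN$, then the degree of $W$ on it is the sum of the $d_j$ over the enclosed points $p_j$.
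\end{pr}
\begin{proof}
Translate as in Proposition \ref{Prop: centre}, and denote by $q_j'$ the translates of the points in the definition of admissibility. The translated tiles are controlled, and Lemma \ref{Lem: excess}(i) gives $e(Q)\le(\Lambda+o(1))\lambda$. Put $\varepsilon=\beta^2$.

\emph{Step 1: Reduction to finitely many vortices.} Cover the bad points of $Q$ by the interiors of disjoint closed discs of total radius $C\lambda^3$. We apply the growth process of \cite{Jerrard,Sandier}, see \cite[Theorem 4.2]{SS}. It yields families of disjoint closed discs, indexed by $\tau\ge0$, with increasing unions and with total radius $C\lambda^3\exp(\tau)$. Apart from finitely many times at which discs merge, every disc keeps its centre and its radius satisfies $dr/d\tau=r$. We stop at the time $T\ge\varepsilon\lambda/2$ at which the total radius is $L^\varepsilon$. This is far below the injectivity radius of $Q$.

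On a good circle of radius $r$ and degree $d$ we have $\int|\nabla W|^2\ge d^2/r$. So \eqref{Dirichlet} shows that the integral over $(0,T)$ of the sum of the squared degrees of the discs is at most $C\lambda$. We fix a time at which this sum is at most $C/\varepsilon$, and call the corresponding family $\mathcal B$. The centres of its discs of non-zero degree are called \emph{vortices}. The degree on a Jordan curve in the plane which avoids $\mathcal B$ is the sum of the degrees of the enclosed vortices.

Along a subsequence, the number of vortices $a_i\in Q$ is constant, and the limits
$$
\alpha_{ij}=\lim\lambda^{-1}\log\big(1+\dist(a_i,a_j)\big)\in[0,1]
$$
exist. From now on $\alpha\in(\varepsilon,1)$ is different from all $\alpha_{ij}$. The relation $\alpha_{ij}<\alpha$ is an equivalence relation, and we call its classes \emph{$\alpha$-clusters}. A cluster has diameter $o(L^\alpha)$, and its distance from the other clusters is $\gg L^\alpha$. Its degree $D$, computed in a lift to the plane, is defined up to sign, and we may assume that $|D|$ does not depend on $L$. Each vortex of the lifted cluster has degree $D$ at scale $L^\alpha$.

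Let $F(\alpha)=\sum D^2$, where the sum runs over the $\alpha$-clusters. Choose a compact interval $[\alpha_1,\alpha_2]$ in each component of $(\varepsilon,1)\setminus\{\alpha_{ij}\}$, and apply Lemma \ref{Lem: annulus} around one vortex of each corresponding cluster. All these annuli are disjoint for large $L$. Letting first $L\to\infty$ and then the intervals exhaust the components, we get
\begin{equation}\label{intF}
\int_\varepsilon^1F(\alpha)\,d\alpha\le4k+2 .
\end{equation}

\emph{Step 2: Scales below $\rho$.} Let $\alpha<1-\beta$. The honeycomb has two vertices in $Q$. So by Lemma \ref{Lem: location}, at most two $\alpha$-clusters have odd degree.

By admissibility, there is a disc $B^j$ about $q_j'$ of radius less than $20\rho$ whose boundary has degree $d_j$, avoids $\mathcal B$, and stays at distance at least $\rho/C$ from all vortices. The $B^j$ are disjoint in $Q$, and no $\alpha$-cluster is split by their boundaries. Hence $\sum|D|\ge\sum_j d_j=2k+2$.

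We have $D^2\ge2|D|$ for even $D$ and $D^2\ge2|D|-1$ for odd $D$, with equality only if $|D|\le2$. Therefore
\begin{equation}\label{Fbound}
F(\alpha)\ge2\sum|D|-2\ge4k+2 .
\end{equation}
If $F(\alpha)=4k+2$, then $\sum|D|=2k+2$, exactly two clusters have odd degree, and $|D|\le2$ for all clusters.

Since $(4k+3)(1-\beta-\varepsilon)>4k+2$, the bound \eqref{intF} implies that $F(\alpha_0)=4k+2$ for some $\alpha_0<1-\beta$. Then every $\alpha_0$-cluster of non-zero degree lies in some $B^j$ and has positive degree there. The two odd clusters lie in $B^0$ and $B^{k+1}$. Consequently, each $B^j$ contains exactly one $\alpha_0$-cluster of non-zero degree, and this degree is $d_j$. Let $p_j\in B^j$ be one of its vortices.

\emph{Step 3: Separation.} For $\alpha>\alpha_0$, the $\alpha$-clusters are unions of $\alpha_0$-clusters. The $p_j$ lie close to $I$, and their images under $G\setminus\{1\}$ are at distance at least $L/4$ from $I$. So no cancellation of degrees occurs. We still have $\sum|D|=2k+2$ and at most two odd clusters, and \eqref{Fbound} holds for these $\alpha$ as well. If two of the $p_j$ belong to the same $\alpha$-cluster, the conditions for equality fail, and $F(\alpha)\ge4k+3$.

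Suppose that $|p_i-p_j|=L^{\alpha_*+o(1)}$ for some $i\ne j$. By \eqref{intF},
$$
(4k+2)(1-\varepsilon)+(1-\alpha_*)\le4k+2,
$$
so that $1-\alpha_*\le(4k+2)\beta^2<\beta/2$. Hence $|p_i-p_j|\gg\rho$.

\emph{Step 4: Conclusion.} By Lemma \ref{Lem: location}(i), $p_0$ and $p_{k+1}$ lie within $2\rho$ of vertices, which must be $v_-$ and $v_+$. For $1\le j\le k$, the point $p_j$ lies within $2\rho$ of an edge. This edge is $I$, because $p_j$ is within $22\rho$ of a point of $I$ whose distance from all other edges is at least $100\rho$. Let $q_j$ be the point of $I$ closest to $p_j$, and renumber $1,\dots,k$ according to the order on $I$.

Finally, let $\cN$ be the union of the discs of $\mathcal B$ and of the discs of radius $L^{\alpha_0}$ about the vortices. A Jordan curve avoiding $\cN$ splits no $\alpha_0$-cluster, which gives the formula for the degree.
\end{proof}

\begin{cor}\label{Cor: open}
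Let $K$ be one of the translated tiles of Proposition \ref{Prop: trap}, with $L$ large. Then every tile $\widetilde K$ with $|K\triangle\widetilde K|\le\lambda^3$ and $\cA(\widetilde K)\le\cA_0+k\lambda$ is admissible.
\end{cor}
\begin{proof}
We have $\out(\widetilde K)\le C\lambda^3\le\rho$. By \eqref{L1} and \eqref{cover}, $|W-\widetilde W|\le1/2$ outside discs of total radius $C\lambda^4$. For all $s\in(10\rho,20\rho)$ outside a set of measure $o(\rho)$, the circle $\partial B_s(q_j)$ avoids these discs and $\cN$. On such a circle $\widetilde W$ has no zero and has the same degree as $W$, namely $d_j$.
\end{proof}

\section{Equal-pressure cells can have arbitrarily many faces}\label{Sec: main}

We now have everything that is needed for the main result.

\begin{theo}\label{main}
For every odd positive integer $k$ there are arbitrarily large $L$ and equal-pressure foams in $\R^3$ with the following properties.
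\begin{enumerate}[\upshape (i)]
\item The crystallographic group $\Gamma$ acts simply transitively on the cells. In particular, the foam is triply periodic and its cells are congruent.
\item Every cell has at least $2k+4$ neighbours.
\item A cell minimizes the area among all tiles in an $L^1$-neighbourhood of itself.
\end{enumerate}
\end{theo}
\begin{proof}
\emph{Step 1: Existence and regularity.} Let $\cA_{\min}$ be the infimum of the area over all admissible tiles. By Proposition \ref{Prop: upper}, $\cA_{\min}\le\cA_0+\Lambda\lambda+C$. For each large $L$, Lemma \ref{Lem: compact} provides an admissible tile $K'$ and a tile $K$ with
$$
\cA(K')\le\cA_{\min}+1,\qquad|K\triangle K'|\le1,\qquad\cA(K)\le\cA_{\min}.
$$
Apply Proposition \ref{Prop: trap} to the tiles $K'$, and translate $K$ along with $K'$. By Corollary \ref{Cor: open}, $K$ is admissible, and
\begin{equation}\label{locmin}
\cA(K)\le\cA(\widetilde K)\qquad\text{for all tiles $\widetilde K$ with }|K\triangle\widetilde K|\le\lambda^3-1,
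\end{equation}
since a tile violating this would be admissible with area below $\cA_{\min}$. Passing to a further subsequence and translating once more, we may assume that the conclusions of Proposition \ref{Prop: trap} hold for $K$ itself.

The images under $\Gamma$ of a ball of radius $1/4$ are disjoint. A modification of the partition $(\gamma K)_\gamma$ in such a ball can therefore be repeated equivariantly in all its images, and this produces a competitor in \eqref{locmin}. So Theorem \ref{Theo: Taylor} applies. As the partition is locally finite and $\Gamma$ is cocompact, $K$ is bounded. Thus the closure of the interface is an equal-pressure foam. We replace $K$ by its open representative, which is a finite union of cells.

\emph{Step 2: $K$ is a single cell.} Split the cells of $K$ into two groups, and let $F,F'\subset E_1$ be their images. Up to a null set, the points of $\partial^*F\setminus\partial^*E_1$ are sheet points with different groups on their two sides. Over almost every simple point, the slice of $K$ is connected, so it lies in one cell and there is no such sheet point. By Lemma \ref{Lem: excess}(ii),
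$$
\cH^2(\partial^*F\setminus\partial^*E_1)\le C\lambda ,
$$
and likewise for $F'$.

Let $H'$ be the set of points of $H$ at distance more than $2\rho$ from $\partial H$. Over $H'$ we have $a\ge1/8$ on all walls, so $F$ has perimeter at most $C\lambda$ there. The length $\theta$ of the slices of $F$ thus satisfies $|D\theta|(H')+\int_{H'}\theta(1-\theta)\le C\lambda$. By the Poincar\'e inequality, one of $F$ and $F'$ has volume $o(L^2)$ over $H'$, and hence total volume $o(L^2)$. Lemma \ref{Lem: clearing} with $\varphi\equiv-1$ and $r=L$ improves this to $C\lambda^2$, uniformly in the splitting.

Adding the cells to one group one at a time, we conclude that some cell $K_0$ satisfies $|K\setminus K_0|\le C\lambda^2$. Suppose that $K\ne K_0$. Any two cells of the foam are joined by a chain of neighbours. So there are a cell $K_1\ne K_0$ of $K$ and $\gamma\in\Gamma$ such that $\gamma K_1$ is a neighbour of $K_0$. Replacing $K_1$ by $\gamma K_1$ gives a tile whose interface has lost a face and gained nothing. This contradicts \eqref{locmin}. Hence $K=K_0$, and (i) and (iii) are proved.

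\emph{Step 3: Counting neighbours.} Let $\Omega$ be the rectangle of width $8\rho$ whose midline is the part of $I$ at distance at least $10\rho$ from $v_\pm$. Only the columns $1$ and $t$ are near points of a neighbourhood of $\Omega$. Lemma \ref{Lem: excess}(iv) gives $\partial_{x_1}\theta_1\le Ce$ there, so that
\begin{equation}\label{mono}
\int_\Omega(\partial_{x_1}\bar\theta_1)^+\le C\lambda .
\end{equation}
The function $\sum_A\theta_A1_{\R^2\setminus AH_\rho}$ has integral $\out(K)\le C\lambda^2$ over $Q$. By \eqref{cover}, we can enlarge $\cN$ by discs of total radius $C\lambda^3$ so that the average of this function over $B_{1/\lambda}(x)$ is at most $1/10$ for $x\notin\cN$. On $\Omega\setminus\cN$ we then have
$$
\bar\theta_1+\bar\theta_t\ge\tfrac9{10},\qquad \bar\theta_1\ge\tfrac9{10}\ \text{ if }x_1<\tfrac L2-3\rho,\qquad \bar\theta_t\ge\tfrac9{10}\ \text{ if }x_1>\tfrac L2+3\rho .
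$$
Choose $s\in(3\rho,4\rho)$ such that the lines $x_1=L/2\pm s$ avoid $\cN$ in $\Omega$. For $j=0,\dots,k$, join these lines by a segment $T_j$ parallel to the $x_1$-axis, which passes between $q_j$ and $q_{j+1}$ at distance at least $10\rho$ from both. By \eqref{mono}, we can arrange that $T_j$ avoids $\cN$ and that the total increase of $\bar\theta_1$ along $T_j$ is at most $1/10$.

Pick $y_j\in T_j$ with $\bar\theta_1(y_j)=1/2$. On $T_j$ we have $\bar\theta_1\ge2/5$ to the left of $y_j$ and $\bar\theta_t\ge3/10$ to its right. Put
$$
\iota_j=m_1(\hat y_j)-m_t(\hat y_j)\in\tfrac12+\Z .
$$
The rectangle between $T_{j-1}$ and $T_j$ encloses $p_j$ and no other $p_i$, so its boundary has degree $2$. By Lemma \ref{Lem: loop}, this degree equals $2(\iota_{j-1}-\iota_j)$. Hence $\iota_j=\iota_0-j$.

On the vertical line over $\hat y_j$, the interval of $K$ is adjacent to those of the cells $(t,\iota_j\pm\frac12)K$. So $K$ has the $k+2$ neighbours
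$$
(t,n)K,\qquad n=\iota_0+\tfrac12,\ \iota_0-\tfrac12,\ \dots,\ \iota_0-k-\tfrac12 .
$$
The cells $(t,n)^{-1}K$ are $k+2$ further neighbours. This proves (ii).
\end{proof}

Different neighbours meet a cell in different faces. We therefore obtain:

\begin{cor}
The average number of faces per cell of a triply periodic equal-pressure foam has no upper bound. Infinitely many combinatorial types of cells occur in such foams, even among those whose cells are all congruent.
\end{cor}

\subsection{Further questions}

The proof never examines the foam inside the cores of the dislocations, and it uses no information about them beyond Plateau's laws. For this reason it determines neither the exact number of faces nor the topology of a cell. We expect the cores to be as simple as possible.

\begin{conj}
The foams in Theorem \ref{main} can be chosen so that the cells are homeomorphic to balls and the faces to discs.
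\end{conj}

Property (iii) concerns competitors with the same symmetry group. We do not know whether these foams are also stable under volume preserving perturbations of larger period. Nor does the method decide whether a tetrahedron or a dodecahedron can be a cell of an equal-pressure foam.

\begin{appendices}
\section{The proof of Proposition \ref{Prop: upper}}\label{App}

Let $q_0=v_-,q_1,\dots,q_{k+1}=v_+$ be equally spaced on $I$, and identify $\R^2$ with $\mathbb C$. The function
$$
Z(x)=\prod_{j=0}^{k+1}\sin^{d_j}\frac{\pi(x-q_j)}L
$$
is invariant under $t$, since $\sum_jd_j$ is even. Its winding number along a period of the line $x_2=\pm h/2$ is $\mp(k+1)$. We deform $Z/|Z|$ in thin collars of these two lines, by a deformation depending only on $x/L$, so that it equals
$$
\exp\big(\mp2\pi i(k+1)(x_1-L/4)/L\big)\qquad\text{near }x_2=\pm h/2 .
$$
These two expressions correspond to each other under $g$. So the map on the strip $|x_2|\le h/2$ extends to a $G$-invariant map $\omega$ into the unit circle, smooth away from the images of the $q_j$. Near $q_j$ we have $|\nabla\omega|=d_j/|x-q_j|+O(1/L)$.

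Write $\omega=\exp(4\pi iu)$ in the interior of $H$, and put $u_A=u\circ A^{-1}$ in $AH$. Across the edges, these functions have locally constant jumps in $\frac12\Z$. We need all jumps to lie in $\frac12+\Z$.

Between $q_j$ and $q_{j+1}$, the jump $u_1-u_t$ is half the winding number of $\omega$ along a period in the $x_1$-direction. This winding number is $k-2j$, which is odd. The three jumps around $v_+$ add up to $\pm\frac12$. So the jumps on the other two edges at $v_+$, which represent the other two orbits of edges, are either both in $\frac12+\Z$ or both in $\Z$. In the second case we multiply $\omega$ by the $G$-invariant factor $\exp(2\pi ix_2/h)$. This adds $x_2/(2h)$ to $u$, changes these two jumps by $\pm\frac12$, and leaves the jumps on $I$ unchanged.

Let $\mathcal D$ be the union of the unit discs about all images of the $q_j$. These points include all vertices. We have
\begin{equation}\label{upperDir}
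\frac12\int_{H\setminus\mathcal D}|\nabla u|^2=\frac{2\pi\lambda}{32\pi^2}\sum_jd_j^2+O(1)=\Lambda\lambda+O(1).
\end{equation}
Let $\ell=1/(2\sqrt3)$, and let $\theta$ be the truncation to $[0,1]$ of $\frac12-d_H/\ell$, where $d_H$ is the signed distance to $\partial H$, positive outside $H$. Outside $\mathcal D$, continue $u$ across the edges to the set $\{\theta>0\}$ so that $\omega=\exp(4\pi iu)$ still holds. Define
$$
K=\big\{(x,z):x\notin\mathcal D,\ |z-u(x)|<\theta(x)/2\big\}\ \cup\ \big((H\cap\mathcal D)\times(0,1)\big).
$$
Outside $\mathcal D$, the slices of the sets $AK$ are as in (S2) on the strips of width $\ell$ along the edges, because the jumps lie in $\frac12+\Z$. Elsewhere they are as in (S1). Hence $K$ is a tile with $\out(K)=0$, and its phase equals $\omega$ outside $\mathcal D$. In particular, $W$ has degree $d_j$ on $\partial B_s(q_j)$ for $10\rho<s<20\rho$.

It remains to estimate the area. The interface over $\overline{\mathcal D}$ contributes $O(1)$. Outside $\mathcal D$ and the strips, the interface is one graph with area element at most $1+\frac12|\nabla u|^2$. Over the strips it consists of the two graphs $u\pm\theta/2$, where $|\nabla\theta|/2=\sqrt3$. The terms linear in $\nabla u$ cancel in the sum of their area elements, so this sum is at most $4+|\nabla u|^2$. The edges have total length $\sqrt3L$ in $Q$, so the strips have area at most $L/2$. The integral of $|\nabla u|^2$ over the strips outside $\mathcal D$ is $O(1)$. With \eqref{upperDir} we arrive at
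$$
\cA(K)\le|H|+\frac32L+\Lambda\lambda+C .
$$
Since $\Lambda<k$, the tile is controlled for large $L$, and hence admissible. \qed
\end{appendices}

\end{document}
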